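\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}\newcommand{\fs}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}\newcommand{\fd}{\mathfrak d}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cof}{cof}\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\diag}{diag}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Tartar's conjecture for algebraic groups]{Tartar's conjecture for
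connected algebraic groups and the smoothness of Lipschitz maps of
$G$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\subset GL(n,\R)$ be the identity component of a real algebraic group.
We study Lipschitz maps whose differential lies almost everywhere in a compact
subset of $G$. Assuming that the Lie algebra of $G$ has no operators of
rank~1, we prove that (1) gradients of approximate solutions are strongly
compact, so Tartar's conjecture holds for $G$; (2) entire solutions are affine;
(3) Lipschitz maps with Jacobian bounded away from zero that carry one smooth
$G$-structure to another are smooth. One rank-1 operator destroys all three
properties. The results cover all such groups of finite type, reductive or not.
\end{abstract}

\keywords{Differential inclusion, rank-one connection, $G$-structure, Cartan
prolongation, gradient Young measure}
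\maketitle
\tableofcontents

\section{The problem. Steps of the proof. Results}

Throughout, $V=\R^n$. We call a group $G\subset GL(V)$ \textit{admissible} if it
is the identity component, in the usual topology, of a real algebraic group. A
subspace of $\End V$ is \textit{elliptic} if it contains no operator of rank~1. A
group is elliptic if its Lie algebra is. In particular, groups of finite type
are elliptic, see \cite{Ko}.

For a closed subgroup $G$, a \textit{$G$-map} is a Lipschitz map $f$ from a
domain of $V$ to $V$ such that $Df$ lies almost everywhere (a.e.) in a compact
subset of $G$. In other words, $Df\in G$ and $|\det Df|\ge c>0$ a.e.
\textbf{We do not assume that $f$ is injective.}

\subsection{A wider picture}
Suppose two matrices of a set $K$ differ by an operator of rank~1; this is
called a \textit{rank-$1$ connection}. Then the inclusion $Df\in K$ has rapidly
oscillating piecewise affine solutions. Tartar \cite{Ta} conjectured that this
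is the only obstruction to compactness of the gradients of approximate
solutions. For general sets the conjecture is false, see \cite{M1}. Even a
smooth connected manifold $K$ without rank-1 connections can have nowhere $C^1$
Lipschitz solutions \cite{MS}. So the problem is to find the natural classes of
sets for which the conjecture is true.

It is true for linear subspaces \cite{Ta}, for connected sets of $2\times2$
matrices \cite{Sv}, and for the groups $SO(n)$ and $\R_+\cdot SO(n)$, see
\cite{Re}. The last two cases are tied to the theorems of Myers--Steenrod and
Liouville: isometries and conformal maps of low regularity are smooth. Their
proofs use the positivity of the metric, which has no analog for a general group.

\subsection{Problems A to C} For which admissible groups $G$ do the following
hold?

\textbf{A) Compactness.} If $K\subset G$ is compact, the maps $f_k$ are
uniformly Lipschitz on a domain, and $\dist(Df_k,K)\to0$ in measure on compact
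subsets, then the sequence $Df_k$ is precompact in $L^1_{loc}$.

\textbf{B) Liouville property.} Every $G$-map $V\to V$ is affine.

\textbf{C) Regularity.} Every $G$-map is smooth, and so is every map of the same
kind between manifolds with smooth $G$-structures.

As far as we know, the answers were known only for particular groups, see
Section~\ref{hist}.

\subsection{The steps of the proof}\ 

\textbf{Step 1.} We enlarge $G$ to a group $\widehat G$ cut out by inequalities
between minors. For $\widehat G$, a Lipschitz solution yields solutions of the
\textit{linearized} equation.

\textbf{Step 2.} If $G$ is irreducible or unipotent, the passage to $\widehat G$
creates no operators of rank~1. This gives the Liouville property in these two
basic cases.

\textbf{Step 3.} The Liouville property of $\widehat G$ implies compactness.

\textbf{Step 4.} A general group is reduced to the basic cases.

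\textbf{Step 5.} Compactness and the Liouville property imply regularity.

\medskip
Our results are as follows.

\begin{Theorem}[Solution of Problems A and B]\label{main1}
For an admissible group $G$, the following conditions are equivalent:

\emph{1)} $G$ is elliptic;\qquad \emph{2)} $G$ has no rank-$1$ connections;

\emph{3)} $G$ has property \emph{A};\qquad \emph{4)} $G$ has property \emph{B}.
\end{Theorem}

\begin{Theorem}[Solution of Problem C]\label{main2}
Let $G$ be admissible and elliptic. Let $M$ and $N$ be $n$-manifolds with
$G$-structures of class $C^{k,\alpha}$, where $k\ge0$ and $0<\alpha<1$. Let
$f:M\to N$ be locally Lipschitz, with Jacobian locally bounded away from zero.
Suppose that $Df$ carries distinguished frames to distinguished frames a.e. Then
$f$ is a local diffeomorphism of class $C^{k+1,\alpha}$. If the structures are
smooth (resp., analytic), then so is $f$.
\end{Theorem}

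For example, Theorem~\ref{main2} applies to pseudo-Riemannian metrics of any
signature and, for $n\ge3$, to their conformal classes, provided that both the
time and the space orientations are preserved. It applies equally to
non-reductive groups, whose invariant distributions need not be integrable.

\subsection{Warning: the hypotheses cannot be dropped}\label{sharp}\ 

1) \textit{Ellipticity.} Let $X=a\otimes\xi$, where $a\in V$ and $\xi\in V^*$,
be a rank-1 operator in the Lie algebra $\fg$ of $G$. Then $e^X-I$ is a non-zero
multiple of $X$, so $G$ has a rank-1 connection. If $I$ and $I+a\otimes\xi$ lie
in $G$, then $x\mapsto x+\phi(\xi(x))a$ is a $G$-map for every Lipschitz
function $\phi$ with $\phi'\in\{0,1\}$. So A, B and C all fail.

Thus, in Theorem~\ref{main1}, each of 3) and 4) implies 2), and 2) implies 1).
\textbf{It remains to deduce 3) and 4) from 1).}

2) \textit{Algebraicity.} Let $R_t$ be the rotation of the plane through the
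angle $t$. The group $\{\diag(e^t,R_t)\}\subset GL(3,\R)$ is closed, connected
and of finite type. It contains $\diag(e^{2\pi},1,1)$, so it has a rank-1
connection.

3) \textit{Connectedness.} The group of diagonal and antidiagonal matrices in
$SL(2,\R)$ has no rank-1 connections. Nevertheless, it admits bi-Lipschitz
solutions that are not $C^1$, see \cite{KMSX}.

\section{Background}

\subsection{Minors}
For $A\in\End V$, set $\Lambda(A):=\bigoplus_{j=0}^n\Lambda^jA$. A function on
$\End V$ is \textit{polyaffine} if it is a linear function of $\Lambda(A)$,
\textit{i.e.}, a linear combination of minors and of the constant 1.

\subsection{Gradient measures}\label{GM}
We use this short name for compactly supported homogeneous gradient Young
measures. The barycenter of $\nu$ is denoted by $\bar\nu$. The following facts
can be found in \cite{KP,M1}.

(Y1) A compactly supported probability measure $\nu$ on $\End V$ is a gradient
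measure if and only if $\int q\,d\nu\ge q(\bar\nu)$ for all quasiconvex $q$. In
particular, $\int\Lambda\,d\nu=\Lambda(\bar\nu)$.

(Y2) Equivalently, $\nu$ is the weak limit of the distributions of
$\bar\nu+D\varphi_k$ on the unit cube $Q$. Here the $\varphi_k:V\to V$ are
$\mathbb Z^n$-periodic and uniformly Lipschitz, and tend to 0 uniformly.

(Y3) Let $f_k$ be uniformly Lipschitz and let $f_k\to f$ locally uniformly. Then
a subsequence of $Df_k$ generates a Young measure $(\nu_x)$. Almost every
$\nu_x$ is a gradient measure with barycenter $Df(x)$. It is supported on a
compact set $K$ if $\dist(Df_k,K)\to0$ in measure. If almost all $\nu_x$ are
Dirac measures, the subsequence converges in $L^1_{loc}$.

By (Y3), \textbf{property A holds if all gradient measures supported on $G$ are
Dirac measures}.

By (Y2), left multiplication by a constant matrix preserves gradient measures.
So does the passage to a diagonal block. This follows from (Y1), because a
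quasiconvex function of a block is quasiconvex by Fubini's theorem.

\subsection{Elliptic subspaces}\label{ell}
Let $\fh\subset\End V$ be elliptic, and let $\Pi$ be the orthogonal projection
onto $\fh^\perp$. Then $|\Pi(a\otimes\xi)|\ge c|a||\xi|$. The Fourier transform
gives
\begin{equation}\label{korn}
\int_Q|Dw|^2\le C\int_Q|\Pi Dw|^2\quad\text{for periodic Lipschitz }w.
\end{equation}
It also shows that bounded distributional solutions $Z:V\to V$ of $\Pi DZ=0$ are
constant. All local distributional solutions are analytic.

\subsection{Linear Lie algebras}\label{alg}
We need two classical results. In both, $W$ is a complex space.

(L1) (\cite{GQS}, see also \cite{Ko}.) The Cartan prolongation of
$\fh\subset\fgl(W)$ is finite-dimensional if and only if $\fh$ has no operator
of rank~1. If $\fh$ is irreducible, contains such an operator, and $\dim W\ge2$,
then $[\fh,\fh]$ is $\fsl(W)$ or $\fsp(W)$.

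(L2) (\cite{Dy}, \cite[Theorem 11.6]{Ka}.) Let a semisimple $\fs\subset\fgl(W)$
contain a nilpotent operator with a single Jordan block. Then $\fs$ is one of
the following: $\fsl(2)$ acting irreducibly; $\fsl(W)$; $\fsp(W)$; $\fso(W)$
with $\dim W$ odd; $G_2$ with $\dim W=7$.

An irreducible real module either has an invariant complex structure or is
absolutely irreducible. In the latter case an invariant bilinear form is unique
up to a factor, and so can be taken real. Hence a subalgebra of $\fgl(V)$ whose
complexification is $\fsl$, $\fsp$ or $\fso$ of $V_\C$ is $\fsl(V)$, $\fsp(V)$
or $\fso(p,q)$, respectively.

\subsection{Quasiregular maps}\label{qr}
Let $n\ge2$, and let $f:V\to V$ be Lipschitz with $\det Df\ge c>0$ a.e. Then $f$
is quasiregular and non-constant, hence open. The set $\Omega_f$ of points near
which $f$ is injective is open, connected and of full measure, and the local
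inverses of $f$ are quasiconformal, see \cite{Ri}. Their differentials are
bounded, so $f$ is locally bi-Lipschitz on $\Omega_f$.

\section{Step 1. The envelope of a group. Linearization}

Let $G\subset GL(V)$ be closed and connected. The closed convex hull
$\mathcal C$ of $\Lambda(G)$ is stable under multiplication. Hence
\[
\widehat G:=\{A\in GL(V)\mid \Lambda(A)\in\mathcal C\text{ and }
\Lambda(A^{-1})\in\mathcal C\}
\]
is a closed subgroup containing $G$. We call it the \textit{envelope} of $G$ and
denote its Lie algebra by $\widehat\fg$.

A polyaffine function which is non-negative on $G$ is non-negative on
$\widehat G$. In particular, $\det>0$ on $\widehat G$. Let $\mathcal P$ be the
set of polyaffine functions $\ell$ with $\ell|_G\ge0$ and $\ell(I)=0$. Let
$\ell'$ denote the differential of $\ell$ at $I$.

\begin{Lemma}[Properties of the envelope]\label{env}
\emph{1)} We have
\[
\widehat\fg=\{X\mid \ell'(X)=0\text{ for all }\ell\in\mathcal P\}.
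\]

\emph{2)} The barycenters of the gradient measures supported on a compact set
$K\subset\widehat G$ lie in a compact subset of $\widehat G$.
\end{Lemma}

\begin{proof}
1) Every $\ell\in\mathcal P$ attains its minimum over $\widehat G$ at $I$, so
$\ell'$ vanishes on $\widehat\fg$.

Conversely, let $\ell'(X)=0$ for all $\ell\in\mathcal P$, and write
$\Lambda(e^{tX})=e^{tY}$. Let $\mathcal K$ be the closed convex cone generated
by $\mathcal C-1$. If a linear functional $\lambda$ is non-negative on
$\mathcal K$, then $\lambda\circ\Lambda-\lambda(1)\in\mathcal P$, so
$\lambda(Y)=0$. By the bipolar theorem, $\R Y\subset\mathcal K$. For
$c\in\mathcal C$ and $s\ge0$, we have
\[
e^{s(c-1)}=\sum_j e^{-s}\frac{s^j}{j!}\,c^j\in\mathcal C.
\]
Hence $\exp\mathcal K\subset\mathcal C$, and $e^{tX}\in\widehat G$ for all $t$.

2) By (Y1), $\Lambda(\bar\nu)\in\mathcal C$ and $\det\bar\nu\ge\min_K\det>0$.
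Besides, $\bar\nu$ is bounded. The entries of $\det A\cdot\Lambda(A^{-1})$ are
polyaffine functions of $A$. Therefore
\[
\Lambda(\bar\nu^{-1})=\int\Lambda(g^{-1})\,\frac{\det g}{\det\bar\nu}\,d\nu(g)
\in\mathcal C.\qedhere
\]
\end{proof}

\begin{Lemma}[Linearization]\label{lin}
Let $f$ be a bi-Lipschitz $\widehat G$-map, and let $e\in V$. Then the vector
field $Z:=(Df\cdot e)\circ f^{-1}$ satisfies $DZ\in\widehat\fg$ in the sense of
distributions.
\end{Lemma}

\begin{proof}
On a compact subset of the image of $f$, set $u_t(y):=f(f^{-1}(y)+te)-y$ for
small $t$. Then $|u_t|\le C|t|$, and $u_t/t\to Z$ a.e. as $t\to0$. Further,
\[
I+Du_t(f(x))=Df(x+te)\,Df(x)^{-1}\in\widehat G\quad\text{a.e.}
\]
So the $Du_t$ are uniformly bounded. They tend to 0 in $L^1_{loc}$, since
translations are continuous in $L^1$.

Let $\ell\in\mathcal P$. Then
\[
0\le\ell(I+Du_t)=\ell'(Du_t)+m(Du_t),
\]
where $m$ is a linear combination of minors of order $\ge2$. Each such minor is
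a divergence, because
\[
du^{a_1}\wedge\dots\wedge du^{a_j}\wedge dx^J
=d(u^{a_1}du^{a_2}\wedge\dots\wedge du^{a_j}\wedge dx^J).
\]
Hence, for any test function $\psi$,
\[
\Big|\int\psi\,m(Du_t)\Big|\le C\int|D\psi|\,|u_t|\,|Du_t|=o(t).
\]
Take $\psi\ge0$ and divide the inequality $\int\psi\,\ell(I+Du_t)\ge0$ by $|t|$.
Letting $t\to0$ from either side, we get $\pm\ell'(DZ)\ge0$. It remains to apply
Lemma~\ref{env}.
\end{proof}

\section{Step 2. The two basic cases}

\begin{Lemma}[The logarithm is polyaffine on unipotent matrices]\label{uni}
If $G$ is admissible and unipotent, then $\widehat G=G$.
\end{Lemma}

\begin{proof}
For $N\in\End V$, write $\adj(sI+N)=\sum_{j=0}^{n-1}s^{n-1-j}T_j(N)$. The
entries of $T_j(N)$ are linear combinations of $j\times j$ minors of $N$. If $N$
is nilpotent, then $\adj(sI+N)=s^n(sI+N)^{-1}$, so $T_j(N)=(-N)^j$. Hence the map
\[
\mathcal L(I+N):=N-\sum_{j=2}^{n-1}\frac{T_j(N)}{j}
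\]
has polyaffine entries and coincides with $\log$ on unipotent matrices.

In a suitable basis, $G=\exp\fg$ consists of upper unitriangular matrices. The
conditions ``$A$ is upper unitriangular'' and ``$\mathcal L(A)\in\fg$'' are
polyaffine equations that hold on $G$. So they hold on $\widehat G$. Together
they say that $A\in\exp\fg$.
\end{proof}

\begin{Lemma}[No new rank-1 operators]\label{irr}
Let $G$ be admissible, elliptic and absolutely irreducible, and let $n\ge2$.
Then $\widehat\fg_\C$ has no operators of rank $1$.
\end{Lemma}

\begin{proof}
The algebra $\fg$ is the sum of a semisimple algebra $\fs$ and, possibly, the
real scalars. Suppose the claim is false. By Subsection~\ref{alg},
$[\widehat\fg,\widehat\fg]$ is $\fsl(V)$ (the \textit{first case}) or $\fsp(V)$
(the \textit{second case}). This algebra contains $\fs$.

Since $\Lambda(\widehat G)$ lies in the linear span of $\Lambda(G)$, every
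$\fs_\C$-submodule of $\Lambda^jV_\C$ is $\widehat G$-stable. So, in the first
case, all the $\Lambda^jV_\C$ are irreducible over $\fs_\C$. In the second case,
their primitive parts for $j\le n/2$ are irreducible.

Let $\fb\subset\fs_\C$ be a Borel subalgebra. An irreducible module has just one
$\fb$-stable line. Hence $V_\C$ has at most one $\fb$-stable subspace of each
dimension in the first case. In the second case this is true for isotropic
subspaces.

Let $H$ be the element of the Cartan subalgebra in $\fb$ on which all simple
roots are equal to 2. Let $V_c\subset V_\C$ be its eigenspaces. For $c\ge0$ and
any weight vector $v\in V_c$, the subspace $\C v\oplus\bigoplus_{b>c}V_b$ is
$\fb$-stable. In the second case it is also isotropic. Therefore
$\dim V_{\pm c}\le1$.

All the eigenvalues of $H$ are congruent modulo 2, because $V_\C$ is irreducible
over $\fs_\C$. So $V_\C$ is irreducible over the principal $\fsl(2)$, and (L2)
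applies. We go through its list.

\begin{itemize}
\item The algebras $\fsl(V)$ and $\fsp(V)$ are not elliptic.
\item For $G_2$, the dimension is odd and $\Lambda^2V_\C$ is reducible, which is
impossible.
\item For $\fsl(2)$, the module $\Lambda^2V_\C$ has $\lfloor n/2\rfloor$
irreducible summands. So $n\le3$, or $n=4$ and we are in the second case.
\end{itemize}

Three possibilities remain. For each we exhibit a polyaffine function which is
non-negative on $G$, but takes a negative value on $\widehat G$. This is a
contradiction.

a) \underline{$\fs=\fso(n)$, $n$ odd}. Here $\widehat G\supset SL(V)$. The
function $\det A-\tr A+n-1$ is at least $\lambda^n-n\lambda+n-1\ge0$ on
$\lambda\cdot SO(n)$ for $\lambda>0$. It equals $-\frac12$ at
$\diag(2,\frac12,1,\dots,1)$.

b) \underline{$\fs=\fso(p,q)$, $pq\ne0$, $n$ odd}. Again
$\widehat G\supset SL(V)$. Take an orthonormal basis starting with $p$ positive
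vectors. The upper left $p\times p$ minor does not vanish on $G$. Since $G$ is
connected, it is positive there. It takes negative values on $SL(V)$.

c) \underline{$\fs_\C=\fsl(2)$, $n=4$}. Here $\widehat G\supset Sp(V)$. The
4-dimensional irreducible module of $\mathfrak{su}(2)$ is quaternionic. Hence
$\fs=\fsl(2,\R)$, and $V$ is the space of binary cubics. Consider the principal
minor corresponding to $x^3$ and $x^2y$. For the unimodular substitution
$x\mapsto ax+cy$, $y\mapsto bx+dy$, it is equal to
\[
a^3(a^2d+2abc)-3a^2c\cdot a^2b=a^4\ge0.
\]
The span of $x^3$ and $x^2y$ is Lagrangian, so its stabilizer in $Sp(V)$ induces
all of $GL(2,\R)$ on it. Thus the minor takes negative values on $Sp(V)$.
\end{proof}

\begin{Proposition}[Liouville property in the basic cases]\label{liou}
Let $G$ be admissible and elliptic. Suppose it is unipotent or irreducible. Then
$\widehat G$ is elliptic, and every $\widehat G$-map $f:V\to V$ is affine.
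\end{Proposition}

\begin{proof}
1) \underline{$G$ is unipotent}. This includes the case $n=1$. Here
$\widehat G=G$, and in a suitable basis $f^i=x^i+\phi^i(x^{i+1},\dots,x^n)$. So
$f$ is a bi-Lipschitz homeomorphism of $V$. The fields $Z$ of Lemma~\ref{lin}
are bounded, hence constant by Subsection~\ref{ell}. So $Df$ is constant.

2) \underline{$G$ preserves a complex structure}. Then so does $\widehat G$,
since this condition is linear. A complex linear operator has even real rank, so
$\widehat G$ is elliptic. The map $f$ is holomorphic and Lipschitz, hence affine.

3) \underline{$G$ is absolutely irreducible, $n\ge2$}. By Lemma~\ref{irr} and
(L1), the Cartan prolongation of $\widehat\fg$ is finite-dimensional. A local
solution of $DZ\in\widehat\fg$ is analytic, and its homogeneous Taylor
components lie in this prolongation. So it is a polynomial.

By Lemma~\ref{lin}, near every point of $\Omega_f$ we have $Df=P\circ f$ a.e.
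for a polynomial matrix $P$. This $P$ is unique because $f$ is open. Since
$\Omega_f$ is connected and of full measure, one and the same $P$ works a.e. on
$V$. Thus $f$ is of class $C^1$, and $(Df)^{-1}$ is bounded. By Hadamard's
global inverse function theorem, $f$ is onto. So $P$ is bounded, hence constant.
\end{proof}

\section{Step 3. From the Liouville property to compactness}

\begin{Proposition}[Compactness in the basic cases]\label{dirac}
Let $G$ be as in Proposition~$\ref{liou}$. Then every gradient measure $\nu$
supported on $\widehat G$ is a Dirac measure.
\end{Proposition}

\begin{proof}
By Lemma~\ref{env}, $\bar\nu\in\widehat G$. Multiplying by $\bar\nu^{-1}$, we
may assume that $\bar\nu=I$. Let $K$ be the support of $\nu$, and let
$u_k=\id+\varphi_k$ with $\varphi_k$ as in (Y2). We must show that $Du_k\to I$
in measure. Below, constants do not depend on $k$.

1) \textit{The maps are almost affine at all scales.} The functions
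$e_k:=\dist(Du_k,K)$ satisfy $\int_Qe_k\to0$. Choose $\eta_k\to0$ with
$\eta_k^{-1}\int_Qe_k\to0$. Let $\mathcal M$ be the Hardy--Littlewood maximal
operator. The set $E_k:=\{\mathcal Me_k\le\eta_k\}$ is closed and periodic. By
the weak type $(1,1)$ inequality, $|Q\setminus E_k|\to0$.

We claim that there are $\eps_k\to0$ with the following property. If $s>0$ and
$\dist(x,E_k)\le s$, then for some $B\in\widehat G$
\begin{equation}\label{flat}
|u_k(y)-u_k(x)-B(y-x)|\le\eps_ks\quad\text{for }|y-x|\le2s.
\end{equation}
Indeed, take any $x_k$ and $s_k>0$ with $\dist(x_k,E_k)\le s_k$, and set
\[
w_k(z):=\frac{u_k(x_k+s_kz)-u_k(x_k)}{s_k}.
\]
By the definition of $E_k$, we have $\dist(Dw_k,K)\to0$ in $L^1_{loc}(V)$. By
(Y3) and Lemma~\ref{env}, every locally uniform limit of a subsequence of $w_k$
is a $\widehat G$-map. By Proposition~\ref{liou}, it is an element of
$\widehat G$. The claim follows by the Arzel\`a--Ascoli theorem.

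Enlarge $\eps_k$ so that $\eps_k\ge\eta_k+\sup|\varphi_k|$. Fix a large $k$,
drop it from the notation, and put $\delta:=\sqrt\eps$.

2) \textit{Smoothing at a variable scale.} Let $\rho$ be a radial mollifier
supported in the unit ball, and set $u_s(x):=\int u(x+sz)\rho(z)\,dz$ for
$s\ge0$. This operation preserves affine maps. So, with $x$, $s$, $B$ as in
\eqref{flat},
\begin{equation}\label{moll}
|Du_\sigma(y)-B|+|\partial_\sigma u_\sigma(y)|\le C\eps
\quad\text{for }|y-x|\le\tfrac s2\text{ and }|\sigma-s|\le\tfrac s2.
\end{equation}
Call a pair $(y,s)$ \textit{bad} if $s>0$, $\dist(y,E)\le s$ and
$|Du_s(y)-I|\ge\delta$. Since $|Du_s-I|\le C\eps/s$, bad pairs have
$s\le C\delta$. Set
\[
r(x):=\max\Big\{\dist(x,E),\ \sup_{(y,s)\text{ bad}}(s-|x-y|)\Big\},
\qquad v(x):=u_{r(x)}(x).
\]
The function $r$ is periodic and 1-Lipschitz. The map $v-\id$ is periodic and
Lipschitz.

If $s>r(x)$, then the pair $(x,s)$ is not bad, so $|Du_s(x)-I|<\delta$. On the
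set $\{r>0\}$, the chain rule and \eqref{moll} give
$Dv(x)=(Du_s)(x)|_{s=r(x)}+O(\eps)$ a.e. On the set $\{r=0\}\subset E$, we have
$Dv=Du$, $|Du-I|\le\delta$ and $e\le\eps$ a.e. Thus, a.e. on $V$,
\[
|Dv-I|\le2\delta,\qquad \dist(Dv,\widehat G)\le C\eps.
\]
Let $\Pi$ be the projection onto $\widehat\fg^\perp$. Since $\widehat G$ is a
smooth submanifold, $|\Pi(Dv-I)|\le C(\delta^2+\eps)\le C\eps$. By \eqref{korn},
\begin{equation}\label{small}
\int_Q|Dv-I|^2\le C\eps^2.
\end{equation}

3) \textit{The smoothing changes the map only on a small set.} Let $x\in E$ and
$r(x)>0$. Bad pairs form a closed subset of $\{s>0\}$, so $r(x)=s-|x-y|$ for
some bad pair $(y,s)$. Then $s\le r(y)\le r(x)+|x-y|=s$. Hence $|r-s|\le s/2$ on
the ball $B(y,s/2)$.

By \eqref{moll}, on this ball $|Dv-Du_s(y)|\le C\eps$, so $|Dv-I|\ge\delta/2$.
The ball lies in $B(x,2s)$. Therefore $\mathcal M(|Dv-I|^2)(x)\ge c\eps$. By
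\eqref{small}, such points $x\in Q$ form a set of measure at most $C\eps$.

So $|Q\cap\{r>0\}|\to0$ as $k\to\infty$. Outside this set, $|Du-I|\le\delta$ a.e.
\end{proof}

\section{Step 4. Arbitrary groups. Proof of Theorem \ref{main1}}

\subsection{Notation}
Let $G$ be admissible and elliptic. Take a Levi decomposition $G=L\ltimes U$,
see \cite{OV}. Here $U$ is unipotent, $L$ acts completely reducibly, and both
are admissible and elliptic. Let $\fl$ be the Lie algebra of $L$.

Splitting a composition series of the $G$-module $V$, we get a decomposition
$V=V^1\oplus\dots\oplus V^r$ into irreducible $L$-modules. With respect to it,
$G$ is block upper triangular. Let $g^i$ be the $i$th diagonal block of $g$.
Then $(g^1,\dots,g^r)$ is the $L$-component of $g\in G$.

The blocks $g^i$ form an admissible irreducible group $L_i$ with Lie algebra
$\fl_i$. We call the index $i$ \textit{elliptic} if $L_i$ is elliptic. Let $S$
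be the set of indices with $\dim V^i=1$. For $i\in S$, the $g^i$ are positive
numbers.

The groups $L_i$ may have rank-1 operators. The ellipticity of $L$ then ties the
blocks to one another.

\begin{Lemma}[Relations between the blocks]\label{ties}
\emph{1)} Let $i\notin S$ be non-elliptic. Then there is $j\ne i$ for which one
of the following holds for all $g\in G$:

\emph{a)} $j$ is elliptic, and $g^j$ determines $g^i$ up to a real factor;

\emph{b)} $\dim V^j=\dim V^i$, and in suitable bases
$g^i=\lambda(g)\,\sigma(g^j)$ with $\lambda(g)>0$. Here either $\sigma(B)=B$ for
all $B$, or $\sigma(B)=\cof B$ for all $B$.

\emph{2)} There are real numbers $m_i$, $i\in S$, with $|m_i|>1$, such that
$\prod_{i\in S}(g^i)^{m_i}$ is determined by the blocks $g^j$ with $j\notin S$.
\end{Lemma}

\begin{proof}
1) The module $V^i$ has no invariant complex structure, since $i$ is not
elliptic. So it is absolutely irreducible, and $[\fl_i,\fl_i]$ is $\fsl(V^i)$ or
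$\fsp(V^i)$. This algebra is the image of a simple ideal $\fs\subset\fl$. Some
element of $\fs$ has rank 1 on $V^i$. As $\fl$ is elliptic, $\fs$ acts
non-trivially, hence faithfully, on some $V^j$ with $j\ne i$.

The block $g^j$ determines the adjoint action on $\fs$ of the $L$-component of
$g$. By Schur's lemma, this action determines $g^i$ up to a factor. If $j$ is
elliptic, we get a).

Otherwise the image of $\fs$ in $\fgl(V^j)$ is $\fsl(V^j)$ or $\fsp(V^j)$. Then
the $\fs$-module $V^j$ is isomorphic to $V^i$ or to its dual. The ideal of $\fl$
complementary to $\fs$ acts on $V^i$ and $V^j$ by real scalars. Since $L$ is
connected, we get b).

2) The group $D:=\{g\in L\mid g^j=I\text{ for all }j\notin S\}$ is
semialgebraic, so it has finitely many components. The logarithm maps it onto a
closed subgroup $\fd\subset\R^S$. Hence $\fd$ is a linear subspace, namely the
Lie algebra of $D$. By ellipticity, $\fd$ contains no coordinate vector. So a
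generic vector $(m_i)\in\fd^\perp$ has no zero coordinates. It remains to
rescale it.
\end{proof}

The next lemma is a triangular version of the results of \cite{M2,LMM} on
diagonal matrices.

\begin{Lemma}[Separately convex functions]\label{sep}
Let $\nu$ be a gradient measure on matrices $(a_{il})$. Let
$T\subset\{1,\dots,n\}$ be such that $a_{il}=0$ on the support of $\nu$ whenever
$i\in T$ and $l<i$. Let $\Phi\in C^2(\R^T)$ be convex in each variable. Then
\[
\int\Phi\big((a_{ii})_{i\in T}\big)\,d\nu\ge
\Phi\big((\bar\nu_{ii})_{i\in T}\big).
\]
\end{Lemma}

\begin{proof}
Take $\varphi=\varphi_k$ as in (Y2). For $i\in T$, set
$w_i:=\bar\nu_{ii}+\partial_i\varphi^i$. For $0<\theta<1$, consider the heat
semigroup $H_s:=\exp(s\sum_l\theta^l\partial_l^2)$ on periodic functions. For
the norm of $L^2(Q)$ we have
\begin{equation}\label{heat}
\int_0^\infty\theta^l\|\partial_lH_sv\|^2\,ds\le\tfrac12\|v\|^2.
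\end{equation}
Differentiating $\int_Q\Phi(H_sw)$ with respect to $s$ and integrating by parts,
we get
\[
\int_Q\Phi(w)-\Phi\big((\bar\nu_{ii})\big)=\sum_{i,j,l}\int_0^\infty\!\!\int_Q
\theta^l\,\Phi_{ij}(H_sw)\,\partial_lH_sw_i\,\partial_lH_sw_j\,dx\,ds.
\]
The terms with $i=j$ are non-negative. If $i\ne j$, then $l$ differs from one of
these indices, say $l\ne i$. Since
$\partial_lw_i=\partial_i(\partial_l\varphi^i)$, inequality \eqref{heat} gives
\[
\int_0^\infty\theta^l\|\partial_lH_sw_i\|^2ds\le
\tfrac12\theta^{l-i}\|\partial_l\varphi^i\|^2.
\]
For $l<i$ the right-hand side tends to 0 as $k\to\infty$. For $l>i$ it is at
most $C\theta$.

The factor $\Phi_{ij}(H_sw)$ is bounded uniformly in $k$ and $\theta$, by the
maximum principle. The factor containing $w_j$ is controlled by \eqref{heat}.
By the Cauchy--Schwarz inequality, the terms with $i\ne j$ are at most
$C\sqrt\theta+o(1)$ in absolute value. Let $k\to\infty$, and then $\theta\to0$.
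\end{proof}

\subsection{Proof of property A}
Let $\nu$ be a gradient measure supported on $G$. Put $A:=\bar\nu$; this matrix
is block upper triangular. Here ``constant'' means constant on the support of
$\nu$.

1) \underline{Elliptic indices}. The distribution of $g^i$ is a gradient measure
on $L_i$. By Proposition~\ref{dirac}, $g^i$ is constant.

2) \underline{Non-elliptic indices $i\notin S$}. We first show that $g^i=\mu B$,
where $B$ is a fixed invertible matrix and $\mu$ is a real function. In case a)
of Lemma~\ref{ties}, this follows from 1).

In case b), let $\ell$ be a linear functional with $\ell(A^i)=0$. On block
triangular matrices, the product of a minor of the $i$th block and a minor of
the $j$th block is a minor of the whole matrix. So (Y1) gives
\[
\int\lambda(g)^{-1}\ell(g^i)^2\,d\nu=\int\ell(g^i)\,\ell(\sigma(g^j))\,d\nu
=\ell(A^i)\,\ell(\sigma(A^j))=0.
\]
Thus $g^i\in\R A^i$, as required.

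Now apply (Y1) to a principal $2\times2$ minor of $B^{-1}g^i=\mu I$. We get
$\int\mu^2d\nu=(\int\mu\,d\nu)^2$. So $g^i$ is constant.

3) \underline{Indices $i\in S$}. By 1), 2) and Lemma~\ref{ties}, the product
$\prod_{i\in S}(g^i)^{m_i}$ is a constant $c$. Choose a compact interval in
$\R_+$ that contains the values of all these $g^i$. Extend the functions
$t^{\pm m_i}$ from this interval to $C^2$ functions $\phi_i^\pm$ on $\R$ such
that $\phi_i^\pm$ and $(\phi_i^\pm)''$ are bounded below by a positive constant.

For small $\kappa>0$, both functions
\[
\prod_{i\in S}\phi_i^+(t_i)-\kappa\sum_{i\in S}(t_i-A^i)^2
\qquad\text{and}\qquad\prod_{i\in S}\phi_i^-(t_i)
\]
are convex in each variable. Lemma~\ref{sep} yields
\[
c-\kappa\sum_{i\in S}\int(g^i-A^i)^2d\nu\ge\prod_{i\in S}(A^i)^{m_i},\qquad
c^{-1}\ge\prod_{i\in S}(A^i)^{-m_i}.
\]
The second inequality says that the right-hand side of the first one is at least
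$c$. Hence all the $g^i$ are constant.

4) \underline{The unipotent part}. We have shown that the $L$-component of $g$
is a constant $h\in L$. So $h^{-1}\nu$ is a gradient measure on $U$. By
Proposition~\ref{dirac}, it is a Dirac measure. \qed

\subsection{Proof of property B}
Let $f:V\to V$ be a $G$-map. Write $x=(x^1,\dots,x^r)$ and $f=(f^1,\dots,f^r)$.
Let $A^i(x)$ be the $i$th diagonal block of $Df(x)$. By triangularity, $f^j$ and
$A^j$ do not depend on $x^i$ for $i<j$.

By an \textit{$i$-slice} we mean the map $x^i\mapsto f^i(x)$ with the other
variables fixed. Any two $i$-slices differ by a bounded map, because $f$ is
Lipschitz. Hence
\begin{equation}\label{slice}
\text{if almost all $i$-slices are affine, then $A^i$ is constant on $V$.}
\end{equation}
Note also that a Lipschitz map of $\R^m$, $m\ge2$, with differential $\mu(y)I$
is affine. Indeed, its $l$th component depends on $y_l$ only, so $\mu$ depends
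only on $y_1$ and only on $y_2$. The same holds for the differential $\mu(y)B$,
where $B$ is a fixed invertible matrix.

1) If $i$ is elliptic, then almost all $i$-slices are $L_i$-maps. By
Proposition~\ref{liou} and \eqref{slice}, $A^i$ is constant.

2) Let $i\notin S$ be non-elliptic. In case a) of Lemma~\ref{ties}, $A^i$ is a
variable multiple of a fixed matrix. So it is constant, by the above remark and
\eqref{slice}.

In case b), each of the blocks $A^i$ and $A^j$ determines the other up to a
factor, so we may assume that $i<j$. Then $A^j$ does not depend on $x^i$. On
almost every $i$-slice, $A^i$ is therefore a variable multiple of a fixed
matrix. So $A^i$ is constant. Now $A^j$ is a variable multiple of a fixed
matrix, and it is constant too.

3) By Lemma~\ref{ties}, the product $\prod_{i\in S}(A^i)^{m_i}$ is constant.
Suppose that $i\in S$ is the least index with non-constant $A^i$. Then $A^i$ is
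a function of the $A^j$ with $j>i$, so it does not depend on $x^i$. This
contradicts \eqref{slice}.

4) Thus the $L$-component of $Df$ is a constant $h\in L$, and $h^{-1}f$ is a
$U$-map. It is affine by Proposition~\ref{liou}. \qed

\medskip
Together with Subsection~\ref{sharp}, this proves Theorem~\ref{main1}.

\section{Step 5. Regularity. Proof of Theorem \ref{main2}}

The statement is local. In coordinates, the two structures are given by frame
fields $P(x)$ and $R(y)$ of class $C^{k,\alpha}$ with values in $GL(V)$. The
hypothesis says that, for some compact $K\subset G$,
\begin{equation}\label{incl}
R(f(x))^{-1}\,Df(x)\,P(x)\in K\quad\text{a.e.}
\end{equation}
Let $\omega(x,r)$ be the supremum of the mean oscillations of $Df$ over the
balls contained in $B(x,r)$. Below, $x$ runs over a compact set.

\subsection{The oscillation tends to zero}\label{vmo}
We claim that $\omega(x,r)\to0$ as $r\to0$, uniformly in $x$. Otherwise there
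are balls $B(x_j,r_j)$ with $x_j\to x_0$ and $r_j\to0$ on which the mean
oscillation of $Df$ is bounded below. The maps
\[
f_j(z):=r_j^{-1}R(f(x_0))^{-1}\big(f(x_j+r_jP(x_0)z)-f(x_j)\big)
\]
are uniformly Lipschitz on domains exhausting $V$. They satisfy
$\dist(Df_j,K)\to0$ locally uniformly.

By property A, a subsequence of $Df_j$ converges in $L^1_{loc}$ to the
differential of a $G$-map $V\to V$. By property B, this differential is
constant. This contradicts the choice of the balls.

\subsection{The differential is H\"older continuous}
Let $B=B(y,\varrho)\subset B(x,r)$, with $r$ small, and put
$\omega:=\omega(x,r)$. By \eqref{incl}, on $B$ the matrix $Df$ is within
$Cr^\alpha$ of the compact subset $R(f(y))KP(y)^{-1}$ of the manifold
$\mathcal N:=R(f(y))GP(y)^{-1}$.

Take a point $A$ of this compact subset nearest to the mean value of $Df$ on
$B$. By the John--Nirenberg inequality, the $L^4$-mean of $Df-A$ on $B$ is at
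most $C(\omega+r^\alpha)$.

The tangent space $T_A\mathcal N$ is elliptic, uniformly in $y$ and $A$. Let
$\Pi$ be the projection onto its orthogonal complement, and set
$F:=\Pi(Df-A)$. Then $|F|\le C(|Df-A|^2+r^\alpha)$. So the $L^2$-mean of $F$ on
$B$ is at most $C(\omega^2+r^\alpha)$.

The map $f$ solves the system $\Div(\Pi Df)=\Div F$. This system has constant
coefficients and satisfies the Legendre--Hadamard condition. We use the standard
comparison with a solution of the homogeneous system, see \cite[Ch.~5]{GM},
together with the John--Nirenberg inequality. For $0<\theta<1$, it shows that
the mean oscillation of $Df$ on $B(y,\theta\varrho)$ is at most
$C\theta\omega+C\theta^{-n/2}(\omega^2+r^\alpha)$.

Every ball in $B(x,\theta r/2)$ has the form $B(y,\theta\varrho)$ with
$B(y,\varrho)\subset B(x,r)$. Hence
\[
\omega(x,\theta r/2)\le\big(C\theta+C\theta^{-n/2}\omega(x,r)\big)\,\omega(x,r)
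+C\theta^{-n/2}r^\alpha.
\]
Fix $\theta$ so that $C\theta\le\frac14(\theta/2)^\alpha$. By
Subsection~\ref{vmo}, the expression in brackets is at most
$\frac12(\theta/2)^\alpha$ for all small $r$. Iterating, we get
$\omega(x,r)\le Cr^\alpha$. By the Campanato--Meyers theorem,
$f\in C^{1,\alpha}$. The matrix $Df$ is now invertible everywhere, so $f$ is a
local diffeomorphism.

\subsection{Higher derivatives}
Since $Df$ is continuous, near a given point $x_0$ it solves an equation
\[
\mathcal F(x,f,Df):=\Psi\big(R(f)^{-1}Df\,P(x)\big)=0,
\]
where $\Psi$ is an analytic submersion that locally defines $G$. Let $a_0$ be
the derivative of $\mathcal F$ with respect to its last argument at
$(x_0,f(x_0),Df(x_0))$. The kernel of $a_0$ is elliptic. Hence the second order
system
\[
\Div\big(a_0^{t}\,\mathcal F(x,f,Df)\big)=0
\]
satisfies the Legendre--Hadamard condition near $x_0$.

If $k\ge1$, the difference quotients of $f$ solve linear systems in divergence
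form. Their coefficients and right-hand sides are bounded in $C^{0,\alpha}$. The
Schauder estimates \cite[Ch.~5]{GM} give $f\in C^{2,\alpha}$ and, by induction,
$f\in C^{k+1,\alpha}$. If the structures are analytic, then $f$ is a smooth
solution of an analytic elliptic system. So it is analytic by
\cite[Ch.~6]{Mo}. \qed

\section{On history}\label{hist}

\textbf{Particular groups.} The smoothness of isometries is due to Myers and
Steenrod. The sharp H\"older version is due to Calabi and Hartman \cite{CH}. For
conformal maps of low regularity, see the works of Gehring \cite{Ge} and
Reshetnyak \cite{Re} in the flat case, and of Lelong-Ferrand \cite{LF} in the
curved case. Reshetnyak also proved compactness for these groups. In dimension
2, compactness and regularity follow from \v Sver\'ak's theorems \cite{Sv}.
Groups preserving a product structure are studied in \cite{KMSX}. A parallel
regularity question for maps of Carnot groups is discussed in \cite{KMX}; we do
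not consider it here.

\textbf{Methods.} The relation between rank-1 operators and prolongations goes
back to \'E.~Cartan, see \cite{GQS}. It is an old idea to push a constant vector
field forward and obtain a solution of the linearized equation. It was used for
conformal maps in \cite{Sa,Liu}, and for $C^1$ contact maps in \cite{Le}.
Lemma~\ref{lin} makes it work for Lipschitz maps, at the price of replacing $G$
by $\widehat G$. Step 2 shows that in the basic cases this does no harm.

Step 3 is a variant of the maximal function truncation of Acerbi and Fusco
\cite{AF}. For diagonal matrices, Lemma~\ref{sep} is due to M\"uller \cite{M2}
in dimension 2, and to Lee, M\"uller and M\"uller \cite{LMM} in general. Our
proof of it uses heat extensions in the manner of \cite{PV}. The iteration in
Step 5 is Campanato's.

\textbf{What is not settled.} We do not give a criterion for disconnected
groups, for which the absence of rank-1 connections is not enough. Nor do we
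treat Sobolev maps with unbounded differential.

\end{document}
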